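# The Hasse principle for cubic forms in nine variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a cubic form in nine variables over $\mathbb Q$ has a nontrivial rational zero as soon as it has a nontrivial zero over every $p$-adic field. Nothing is assumed about its singularities. This extends Hooley's theorems on nonary forms, and it implies the recent ten-variable theorem of Bonolis, Browning, Glas and Wang.

## 1. Introduction

Let $F\in\mathbb Z[x_1,\dots,x_n]$ be a cubic form, with zero locus $X\subseteq\mathbb P^{n-1}$. Call $F$ *anisotropic* if $X(\mathbb Q)=\emptyset$. Real points always exist for $n\ge2$, so the Hasse principle is the implication
$$X(\mathbb Q_p)\ne\emptyset\ \text{ for every prime }p\quad\Longrightarrow\quad X(\mathbb Q)\neq\emptyset.\tag{1.1}$$

For $n\ge10$ the left side always holds [Dem50, Lew52]. The right side was proved for $n\ge16$ by Davenport [Dav63], for $n\ge14$ by Heath-Brown [HB07], and recently for $n\ge10$ by Bonolis, Browning, Glas and Wang [BBGW26]. For $n=9$ the left side can fail, and (1.1) is known in special cases, notably:

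- if $X$ is smooth (Hooley [Hoo88], building on Heath-Brown [HB83]);
- if $X$ has only ordinary double points (Hooley [Hoo13]);
- if $X$ has a set of three conjugate singular points (Colliot-Thélène and Salberger [CTS89]).

A conjecture going back to Colliot-Thélène predicts (1.1) whenever $n\geq5$, $X$ is not a cone, and the singular locus has codimension at least $4$ in $X$; see [Bro10, §1]. We settle the case $n=9$, with no condition on the singular locus.

**Theorem 1.1.** *Every cubic form in nine variables over $\mathbb Q$ satisfies* (1.1).

The theorem of [BBGW26] follows by taking a hyperplane section (Remark 6.4). For $n=8$, even the smooth case has so far required a Riemann hypothesis [Hoo14].

Forms equivalent over $\mathbb C$ to the $3\times3$ determinant will be treated algebraically. For the others we argue by contradiction, in what we call the *Anisotropic Setup*: $n=9$, the form $F$ is anisotropic, and $F$ is not linearly equivalent over $\mathbb C$ to the determinant. For $q\geq 1$ and $c\in\mathbb Z^9$, let
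$$S_q(c):=q^{-5}\sum_{a\in(\mathbb Z/q)^\times}\ \sum_{x\in(\mathbb Z/q)^9}e\Big(\frac{aF(x)+c\cdot x}{q}\Big).$$
These sums are real and multiplicative in $q$. For prime $q$ they compare the point counts of $X$ and of its hyperplane section $c\cdot x=0$. With our normalization, square-root cancellation means $S_q(c)\ll1$.

**Theorem 1.2.** *In the Anisotropic Setup, there are closed subschemes $W_1\supseteq W_2\supseteq W_3\supseteq W_4$ of $\mathbb A^9_{\mathbb Z}$, containing the origin, with the following properties.*

1. *Their generic fibres have dimensions at most $8,7,6,4$, respectively.*
2. *The Zariski closure of $W_j(\mathbb Q)$ has codimension at least $(3j+3)/2$.*
3. *Let $j_p(c)$ be the largest $j$ with $c\in W_j(\mathbb F_p)$, or $0$ if there is none. For $q\in\{p,p^2\}$, we have $S_q(c)\ll q^{j_p(c)/2}$ if $p\nmid c$, and $S_q(c)\ll q^{5/2}$ if $p\mid c$. For all but finitely many $p$, we have $S_{p^2}(c)=0$ whenever $j_p(c)=0$.*

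Part (2) says that if square-root cancellation failed for too many rational $c$, then $X$ would have a rational point.

Now let $w\ge0$ be a smooth function supported in $(-\frac12,\frac12)^9$, positive at some real zero of $F$, with $\nabla F\ne0$ on its support. Let $\sigma_\infty>0$ be the density at $0$ of the push-forward of $w(x)\,dx$ under $F$. Put
$$\mathcal N(P):=\sum_{x\in\mathbb Z^9,\ F(x)=0}w(x/P),\qquad \mathfrak S:=\sum_{q\ge1}q^{-4}S_q(0).$$

**Theorem 1.3.** *In the Anisotropic Setup, $\mathfrak S$ converges absolutely, and $\mathcal N(P)=(\sigma_\infty\mathfrak S+o(1))P^6$ as $P\to\infty$.*

Since $\mathcal N(P)=0$ for anisotropic $F$, this forces $\mathfrak S=0$, and Theorem 1.1 will follow.

Our overall plan is that of [BBGW26]. That paper applies Kempf's criterion to anisotropic cubic forms, restricts the rational points on strata by singular support and duality, and uses a stratified geometric sieve. The strata refine those of Fouvry and Katz [FK01]. For smooth hypersurfaces, Wang [Wan23] located the failures of square-root cancellation for hyperplane sections by combining duality with cohomology above the middle degree, and §4 uses the same two tools.

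In $n$ variables, square-root cancellation in the complete sums gives an error $P^{3(n-1)/4+\varepsilon}$ against a main term $P^{n-3}$. The exponents agree at $n=9$, so the power of $P$ available in ten variables is gone. Three further inputs make up for this.

- We need sharper geometry. This includes Theorem 1.2(2), in place of the codimension bound $j+1$ of [BBGW26], and the nine-variable results of §3.
- We need a power saving for every non-generic part of the modulus, however the parts are combined. This is Proposition 5.1.
- We need some saving for generic moduli. Hooley obtained one from a theorem of Katz [Kat89] on the mean of $|S_p(c)|$ for smooth $X$. We use a bilinear argument over small divisors of the modulus, which requires only second moments.

Section 2 fixes conventions and collects background, §3 contains the geometry, and §4 proves Theorem 1.2. Section 5 treats non-generic moduli, and §6 proves Theorems 1.3 and 1.1. Appendix A computes the second moments.

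## 2. General background

**Definition 2.1** (Analytic conventions). We write $e(z)=e^{2\pi iz}$, and $|x|$ for the sup norm. The notation $a\sim B$ means $B\le a<2B$. We write $\operatorname{rad}(r)$ for the product of the primes dividing $r$. The number $\varepsilon>0$ is arbitrarily small and $A$ is arbitrarily large. Implied constants may depend on $F,w,\varepsilon,A$.

**Definition 2.2** (Geometric conventions). Let $T$ be the symmetric trilinear form with $T(x,x,x)=F(x)$. Let $M_x$ be the Hessian matrix at $x$, so that $y^tM_xz=6T(x,y,z)$. Let $\operatorname{Sing}F:=\{x\in\mathbb C^n:\nabla F(x)=0\}$. Dimensions of cones are affine dimensions.

An anisotropic form is *nondegenerate*, meaning that $M_x\ne0$ for $x\ne0$. Indeed, the kernel of $x\mapsto M_x$ is a rational subspace on which $F$ vanishes.

A nondegenerate cubic form with a nontrivial zero $z$ over a field of characteristic $0$ has a nonsingular zero over that field. For if $z$ is singular and $T(z,y,y)\ne0$, then $F(sz+y)=3sT(z,y,y)+F(y)$ has a simple root $s$.

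**Lemma 2.3** (Kempf). *Let $F$ be anisotropic in $n$ variables. Give the vectors of a basis $v_1,\dots,v_n$ of $\mathbb C^n$ integer weights $\lambda_i$. Suppose that $\lambda_i+\lambda_j+\lambda_k\ge0$ whenever $T(v_i,v_j,v_k)\ne0$. Then $\sum\lambda_i\ge0$. If $\sum\lambda_i=0$, then $F$ is linearly equivalent over $\mathbb C$ to the sum $F_0$ of its terms of weight zero.*

*Proof.* Suppose the $\mathrm{SL}_n$-orbit of $F$ is not closed. By [Kem78, Corollary 4.3], $F$ has a limit along a nontrivial one-parameter subgroup defined over $\mathbb Q$. Diagonalize this subgroup over $\mathbb Q$. Some $x_i^3$ has negative weight, so its coefficient vanishes, and $F$ has a rational zero. Hence the orbit is closed.

If $\sum\lambda_i<0$, the weights $n\lambda_i-\sum_j\lambda_j$ would put $0$ in the closure of the orbit. If $\sum\lambda_i=0$, then $F_0$ lies in that closure. ∎

We usually assign weights to the successive steps of a flag, using an adapted basis. For example, let $n=9$. The weights $-1,2$ show that $F$ vanishes on no subspace of dimension $7$. The weights $-2,1$ show that $\operatorname{Sing}F$ contains no subspace of dimension $4$.

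For the rest of this section $n=9$. Let $N_t(x):=\#\{y\bmod t:M_xy\equiv0\bmod t\}$. The next lemma is standard; cf. [HB83].

**Lemma 2.4.** *If $r=m^2t$ with $t\mid m$, then*
$$|S_r(c)|\le t^{1/2}\sum_{a\in(\mathbb Z/m)^\times}\ \sum_{\substack{x\bmod m,\ \ m\mid F(x)\\ m\mid a\nabla F(x)+c}}N_t(x)^{1/2}.$$

*Proof.* Write $a=a_0+mta_1$. The sum over $a_1$ modulo $m$ gives a factor $m$ and the condition $m\mid F(x)$. Next write $x=x_0+mx_1$. The sum over $x_1$ modulo $mt$ vanishes unless $m\mid a_0\nabla F(x_0)+c$. In that case it is $m^9$ times a quadratic Gauss sum modulo $t$, whose absolute value is at most $t^{9/2}N_t(x_0)^{1/2}$. Finally, each unit modulo $m$ has $t$ lifts $a_0$ modulo $mt$. ∎

**Theorem 2.5** (Heath-Brown [HB96, Theorems 1–2, Lemmas 5 and 9]). *Let $Q:=P^{3/2}$. There is a smooth function $h(\lambda,y)$ on $(0,\infty)\times\mathbb R$ such that*
$$\mathcal N(P)=(1+O(Q^{-1}))\,P^6\sum_{q\ge1}\sum_{c\in\mathbb Z^9}q^{-4}S_q(c)J_q(c),\tag{2.1}$$
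*where*
$$J_q(c):=\int w(x)\,h(q/Q,F(x))\,e(-Pc\cdot x/q)\,dx.$$
*The function $h$ vanishes unless $\lambda\le\max(1,2|y|)$, so only $q\ll Q$ contribute. For $\lambda\ll1$ and $b\ge0$,*
$$\partial_y^bh(\lambda,y)\ll_b\lambda^{-1-b}\big(\lambda^A+\min(1,(\lambda/|y|)^A)\big),\tag{2.2}$$
*and $\int f(y)h(\lambda,y)\,dy=f(0)+O_f(\lambda)$ for $f\in C_c^\infty(\mathbb R)$.*

## 3. Establishing geometric constraints on anisotropic forms

Part (1) of the next lemma is due to Davenport [Dav63]. Parts (2) and (3) are variants of the bounds in [BBGW26, §3].

**Lemma 3.1.** *Let $F$ be anisotropic in $n$ variables. Let $W\subseteq\mathbb C^n$ be an irreducible closed cone of dimension $a\ge1$, and let $x\in W$ be general. Put $E:=T_xW$, $K:=\ker M_x$ and $k:=\dim K$. Then $T(E,K,K)=0$, and the following hold.*

1. *If rational points are dense in $W$, then $a+k\le n$. Hence, for $\Lambda\ge1$, there are $O(\Lambda^\rho)$ vectors $\xi\in\mathbb Z^n$ with $|\xi|\le\Lambda$ and $\operatorname{rank}M_\xi=\rho$.*
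2. *If $W\subseteq\operatorname{Sing}F$, then $a\le k$ and $3(a+k)\le4n-6$.*
3. *If $F$ vanishes on $W$ and $W\not\subseteq\operatorname{Sing}F$, then $a+2k\le2n-2$.*

*Proof.* The kernels form a vector bundle on $W$ near $x$. Differentiate $M_xy=0$ along $W$ and pair with a vector of $K$. This gives $T(E,K,K)=0$.

(1) We may take $x$ rational. Then $E\cap K$ is a rational subspace on which $F$ vanishes, so it is zero. For the count, apply this to each component of the Zariski closure of the rational vectors of rank at most $\rho$.

(2) Differentiating $T(x,x,\cdot)=0$ along $W$ gives $E\subseteq K$. Give the flag $\mathbb Cx\subseteq E\subseteq K\subseteq\mathbb C^n$ the weights $-8,-2,1,4$. No term of negative weight occurs, because $T(x,K,\cdot)=0$ and $T(E,K,K)=0$. The weights sum to $4n-6-3(a+k)$, so Lemma 2.3 applies.

(3) Here $x\in E\setminus K$. Choose a basis containing $x$ and bases of $E\cap K$, $E$ and $K$. Give weight $-1$ to $x$ and to the basis vectors in $E\cap K$. Give weight $0$ to the other basis vectors in $K$, weight $1$ to the others in $E$, and weight $2$ to the rest. No term of negative weight occurs, because $T(x,K,\cdot)$, $T(x,x,E)$ and $T(E,K,K)$ all vanish. The weights sum to $2n-2-a-2k$. ∎

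**Proposition 3.2.** *Let $F$ be anisotropic in nine variables.*

1. *If $\dim\operatorname{Sing}F\ge5$, then $F$ is equivalent over $\mathbb C$ to the determinant.*
2. *If $F$ is equivalent over $\mathbb C$ to the determinant, then $X(\mathbb Q_p)=\emptyset$ for some $p$.*

*Proof.* (1) Apply Lemma 3.1(2) to a component $W$ of dimension at least $5$. We get $a=k=5$, and the weights used there sum to zero. So $F$ is equivalent to
$$F_0=x_0\varphi(v)+v\cdot\Psi(l),\qquad (x_0,l,v)\in\mathbb C\times\mathbb C^4\times\mathbb C^4.$$
Here $\varphi$ is a nondegenerate quadratic form and $\Psi$ is a vector of quadratic forms. We choose coordinates so that $v$ and $\Psi$ are $2\times2$ matrices and $\varphi=\det$.

The limit of $W$ under the one-parameter subgroup is a cone of pure dimension $5$ in $\operatorname{Sing}F_0$, and it contains $(1,0,0)$. In the chart $x_0=1$, the equations $\partial F_0/\partial v=0$ define an irreducible four-dimensional graph over the $l$-space. So the whole graph is singular, and $\partial F_0/\partial x_0=0$ gives $\det\Psi(l)=0$ identically.

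By unique factorization, $\Psi=\alpha\beta^t$ for vectors of forms $\alpha,\beta$. Thus $F_0=x_0\det v+\alpha^tv\beta$. If $\alpha$ were constant, then $F_0$ would vanish on the seven-dimensional space $\alpha^tv=0$, which is impossible. The same applies to $\beta$. So the four entries of $\alpha,\beta$ are linear forms, and they are independent by nondegeneracy. Finally,
$$F_0=\det\begin{pmatrix}x_0&-\alpha^t\\ \beta&\operatorname{adj}v\end{pmatrix}.$$

(2) The dual variety $X^\vee$ is a twisted form of $\mathbb P^2\times\mathbb P^2$. It is therefore the Weil restriction of a Severi–Brauer surface over a quadratic étale algebra, and it satisfies the Hasse principle [Poo17, §4.5].

Suppose $X$ has points everywhere locally. Then it has smooth points everywhere locally, and their tangent hyperplanes are local points of $X^\vee$. So $X^\vee(\mathbb Q)\ne\emptyset$. The closure of the Gauss fibre over a rational point is a linear $\mathbb P^3\subseteq X$ defined over $\mathbb Q$. This contradicts anisotropy. ∎

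From now on we work in the Anisotropic Setup. Thus $\dim\operatorname{Sing}F\le4$, and in particular $X$ is geometrically integral.

**Lemma 3.3.** *Let $W\subseteq\{F=0\}$ be an irreducible cone of dimension $a$ on which the Hessian has generic corank $k$. If $a=8$, then $k\le2$. In all cases $a+k\le11$ and $2a+k\le18$. Consequently*
$$\sum_{x\bmod p,\ p\mid F(x)}N_p(x)^{1/2}\ll p^9,\qquad\sum_{x\bmod p,\ p\mid F(x)}N_p(x)\ll p^{11}.\tag{3.1}$$

*Proof.* Suppose $a=8$ and $k\ge3$. At a general $x$, the space $E$ is the kernel of $T(x,x,\cdot)$. Since $T(E,K,K)=0$, there is a quadratic form $\varphi$ on $K$ with $T(y,y,\cdot)=\varphi(y)T(x,x,\cdot)$.

Suppose $\varphi\ne0$ for general $x$. Whenever $\varphi(y)=-1$, both $x+y$ and $x-y$ are singular. These pairs $(x,y)$ form a variety of dimension at least $10$, which injects into $(\operatorname{Sing}F)^2$. This is impossible.

So $\varphi=0$, and $K\subseteq\operatorname{Sing}F$. The pairs $(x,y)$ with $y\in\ker M_x$ form an irreducible variety of dimension at least $11$. Project it to the second factor. The fibre over $y$ lies in $\ker M_y$. So the image is a cone in $\operatorname{Sing}F$ whose dimension and generic corank sum to at least $11$. This contradicts Lemma 3.1(2).

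The two inequalities now follow for $a=8$. They are trivial for $a=0$. For $1\le a\le7$ they follow from Lemma 3.1(2)–(3), which give $a+k\le10$ or $a+2k\le16$. For (3.1), apply them to the components of the loci $\{F=0,\ \operatorname{corank}M_x\ge k\}$ and reduce modulo $p$. ∎

**Lemma 3.4.** *Every hyperplane $H\subseteq\mathbb C^9$ satisfies $\dim\operatorname{Sing}(F|_H)\le4$.*

*Proof.* Suppose $W\subseteq\operatorname{Sing}(F|_H)$ is an irreducible cone of dimension at least $5$. Let $U$ be its span, and let $e\le3$ be its codimension in $U$. By Castelnuovo's bound, at most $e(e+1)/2$ independent quadratic forms on $U$ vanish on $W$. The forms $T(z,\cdot,\cdot)$ with $z\in H$ all vanish on $W$. Hence
$$N:=\{z\in H:T(z,U,U)=0\}\quad\text{has dimension at least }8-e(e+1)/2.$$

*Case 1: $e\le2$.* We claim that $F|_U=0$. A nonzero reducible cubic has its singular locus in a union of two proper subspaces. An irreducible cubic has irreducible general plane sections, each with at most one singular point. So any singular component of codimension at most $2$ is a linear space of codimension $2$. In neither case could $W$ span $U$, which proves the claim.

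It follows that $U\subseteq N$ and $\dim U\le6$. So $e\le1$ and $\dim U+\dim N\ge13$. Give the flag $U\subseteq N\subseteq\mathbb C^9$ the weights $-2,1,4$. They sum to $36-3(\dim U+\dim N)<0$, contradicting Lemma 2.3.

*Case 2: $e=3$.* Now $U=H$ and $\dim N\ge2$. Choose coordinates $(u,v,y)\in\mathbb C^6\times\mathbb C^2\times\mathbb C$ with $H=\{y=0\}$ and with the $v$-plane inside $N$. The weights $0,-2,4$ on $u,v,y$ sum to zero. By Lemma 2.3 and nondegeneracy, $F$ is equivalent to
$$F_0=G(u)+yv_1v_2,$$
where $G=F|_H$ is a nondegenerate form in $u$.

The closure $W'$ of the projection of $W$ to the $u$-space lies in $\operatorname{Sing}G$ and spans $\mathbb C^6$. Its dimension is at least $3$, and is exactly $3$ because $\dim\operatorname{Sing}F_0\le4$. So $\mathbb P(W')$ is a nondegenerate surface in $\mathbb P^5$ whose secant variety lies in $\{G=0\}$. It is not a cone: a vertex would be singular on every quadric containing it, which would make $G$ degenerate. By Severi's theorem [Dal85], it is therefore the Veronese surface.

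The six partial derivatives of $G$ are independent, so they span the quadrics through this surface. Hence $\operatorname{Sing}G=W'$. It follows that $\operatorname{Sing}F_0$ has exactly three components, and their spans intersect in the $u$-space.

The corresponding subspace for $F$ is thus Galois-stable, and so is defined over $\mathbb Q$. The restriction of $F$ to it is singular exactly along a $\mathbb Q$-form of the Veronese surface. This is a Severi–Brauer surface with a zero-cycle of degree $4$, so it has a rational point. This contradicts anisotropy. ∎

## 4. Establishing the stratification

In this section we prove Theorem 1.2. Fix an algebraic Whitney stratification of $X(\mathbb C)$ whose open stratum is the smooth locus; see [GM88, Part I, Chapter 1].

For $c\ne0$, let $H_c:=\{c\cdot x=0\}$. Consider the points of $X$ at which $H_c$ contains the embedded tangent space to the stratum. Let $\Sigma_c\subseteq\mathbb C^9$ be the cone over this set, including the origin. Then
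$$\Gamma_c:=\{x:F(x)=0,\ 0\ne\nabla F(x)\in\mathbb Cc\}\subseteq\Sigma_c\subseteq\operatorname{Sing}(F|_{H_c}).$$
Whitney's condition (a) and upper semicontinuity show that the cones
$$C_j:=\{0\}\cup\{c\neq0:\dim\Sigma_c\ge j\}$$
are closed. By Lemma 3.4, $C_5=\{0\}$.

**Lemma 4.1.** *Let $W\ne\{0\}$ be an irreducible closed cone in the space of vectors $c$. For general $c\in W$, put $L:=(T_cW)^\perp$. Then $L\subseteq H_c$ and $\Sigma_c\subseteq\operatorname{Sing}(F|_L)$.*

*Proof.* The first inclusion holds because $c\in T_cW$. It therefore suffices to prove $\Sigma_c\subseteq L$.

Fix a stratum, and consider the pairs $(x,c)$ with $x$ in its punctured cone and $c$ conormal to that cone at $x$. On this variety $c\cdot dx=0$ and $c\cdot x=0$, so $x\cdot dc=0$. Decompose the part lying over $W$ into smooth irreducible pieces. By generic smoothness, each piece either misses the fibre over a general $c\in W$ or is submersive over it. In the second case, every $\dot c\in T_cW$ lifts to a tangent vector, and so $x\cdot\dot c=0$. ∎

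**Lemma 4.2.** *The cones $C_1,C_2,C_3,C_4$ have dimensions at most $8,7,6,4$. For $1\le j\le4$, the Zariski closure of $C_j\cap\mathbb Q^9$ has codimension at least $(3j+3)/2$.*

*Proof.* Apply Lemma 4.1 to a component $W$ of $C_j$. Its codimension is $\dim L\ge\dim\Sigma_c\ge j$.

Suppose that $j=4$ and $\dim L=4$. Then $\Sigma_c=L$, so $T(L,L,H_c)=0$. Since $L\not\subseteq\operatorname{Sing}F$, a general $x\in L$ determines $[c]=[\nabla F(x)]$. As $[c]$ varies in the four-dimensional variety $\mathbb P(W)$, these points $x$ fill out a set of dimension $8$. They are therefore dense in $\{F=0\}$. But $M_x$ maps $L$ into $\mathbb Cc$, so it has corank at least $3$. This contradicts Lemma 3.3.

Now let $W\ne\{0\}$ be a component of the closure of $C_j\cap\mathbb Q^9$. We may take the general point $c$ to be rational. Then $L$ is rational, so $F|_L$ is anisotropic. Its singular locus has dimension at least $j$. Lemma 3.1(2), applied to $F|_L$, gives $6j\le4\dim L-6$. ∎

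We next relate $\Sigma_c$ to point counts. Work over $\mathbb Z[1/2]$, and let $\Pi$ be the dual projective space. Let $I\subseteq X\times\Pi$ be the incidence divisor, and let $\iota$ be the inclusion of its complement. Put
$$\mathcal A:=R\iota_*\mathbb Q_2,\qquad\mathcal K:=R\mathrm{pr}_{2*}\mathcal A.$$

The divisor $I$ is smooth over $X$. By relative purity, the only nonzero cohomology sheaves of $\mathcal A$ are $\mathbb Q_2$ in degree $0$ and $\mathbb Q_2(-1)|_I$ in degree $1$. The complex $\mathcal K$ is constructible. Its geometric stalk $\mathcal K_c$ is the cohomology of $\mathcal A_c:=\mathcal A|_{X\times\{c\}}$, and there are exact sequences
$$H^i(X)\to H^i(\mathcal K_c)\to H^{i-1}(X\cap H_c)(-1).$$

Over $\mathbb F_p$, the group $H^i(\mathcal K_c)$ therefore has weights at most $i+1$, by [Del80, Théorème 3.3.1]. The trace of Frobenius on $\mathcal K_c$ is $\#X(\mathbb F_p)-p\,\#(X\cap H_c)(\mathbb F_p)$. Summing $e(c\cdot x/p)$ along lines through the origin, we obtain
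$$S_p(c)=p^{-4}\big(1-\operatorname{tr}(\mathrm{Frob}\mid\mathcal K_c)\big)\qquad(p\nmid c).\tag{4.1}$$

**Lemma 4.3.** *If $c\in\Pi(\mathbb C)$, then $H^i(\mathcal K_c)=0$ for $i>7+\dim\Sigma_c$.*

*Proof.* Let $\iota_c$ be the inclusion of $X\setminus H_c$ in $X$. Let $\mathcal C$ be the cone of the base change map $\mathcal A_c\to R\iota_{c*}\mathbb Q_2$.

Near a point of $X\cap H_c$ outside $\mathbb P(\Sigma_c)$, Thom's isotopy lemma identifies the pair $(X,X\cap H_c)$ with the product of $X\cap H_c$ and a pointed disc. There the map is an isomorphism: on both sides, the degree-one cohomology is generated by the Kummer class of a local equation for $H_c$. So $\mathcal C$ is supported on $\mathbb P(\Sigma_c)$.

The degree-$b$ cohomology sheaf of $\mathcal A_c$ has support of dimension at most $7-b$. The same holds for $R\iota_{c*}\mathbb Q_2$, by Artin's theorem for affine morphisms [BBD82, Théorème 4.1.1]. Hence it holds for $\mathcal C$. Thus $H^a(X,\mathcal H^b\mathcal C)=0$ unless
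$$a\le2\min(7-b,\dim\Sigma_c-1)\le6-b+\dim\Sigma_c.$$
So $H^i(X,\mathcal C)=0$ for $i\ge7+\dim\Sigma_c$. Also $H^i(X\setminus H_c)=0$ for $i>7$, since $X\setminus H_c$ is affine. The long exact sequence finishes the proof. ∎

*Proof of Theorem 1.2.* For $1\le j\le5$, let $\Omega_j\subseteq\Pi$ be the constructible set of points $c$ such that either $\dim\Gamma_c\ge j$, or $H^i(\mathcal K_c)\ne0$ for some $i\ge7+j$. Here $\Gamma_c$ is taken over an algebraic closure of the residue field.

Let $W_j$ be the closure in $\mathbb A^9_{\mathbb Z}$ of the origin and the cone over $(\Omega_j)_{\mathbb Q}$. By Lemma 4.3, $W_j(\mathbb C)\subseteq C_j$. Thus (1) and (2) follow from Lemma 4.2, and $(\Omega_5)_{\mathbb Q}$ is empty.

For (3) we may discard finitely many primes. By constructibility, we may then assume that $\Omega_j\subseteq\mathbb P(W_j)$ for $j\le4$, and that $\Omega_5$ is empty.

Suppose $p\nmid c$, and put $j=j_p(c)$. Then $c\notin\Omega_{j+1}$. So $\mathcal K_c$ has weights at most $8+j$, and its stalk dimensions are bounded. Hence (4.1) gives $S_p(c)\ll p^{j/2}$. Lemma 2.4 gives $|S_{p^2}(c)|\le\#\Gamma_c(\mathbb F_p)\ll p^j$, and $\Gamma_c$ is empty if $j=0$.

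Suppose $p\mid c$. Lemma 2.4 and $\dim\operatorname{Sing}F\le4$ give $S_{p^2}(c)\ll p^5$. Also
$$S_p(c)=p^{-4}(p-1)\big(\#X(\mathbb F_p)-\#\mathbb P^7(\mathbb F_p)\big).$$
For a hypersurface of dimension $7$ with singular locus of projective dimension $s$, the last difference is $O(p^{(8+s)/2})$ by [Hoo91, Theorem 2]. Here $s\le3$, so $S_p(c)\ll p^{5/2}$. ∎

## 5. Establishing power savings for non-generic moduli

Define the *generic part* of $q$ at $c$ by
$$g(q,c):=\prod_{p\,\|\,q,\ j_p(c)=0}p.$$
Theorem 1.2 and the trivial bound give
$$S_q(c)\ll q^\varepsilon\,(q/g(q,c))^5.\tag{5.1}$$
For $Z\ge1$ and real $\tau\ne0$, the following weight will majorize our oscillatory integrals:
$$\nu(c):=Z^{9/2}\operatorname{vol}\big\{y\in[-1,1]^9:\ |F(y)|\le Z^{-1/2},\ |\tau\nabla F(y)-c|\le|\tau|Z^{-1/2}\big\}.$$
It is supported on $|c|\ll|\tau|$.

**Proposition 5.1.** *Let $\delta:=1/675$. Let $Y,Y_0,Z\ge1$, put $D:=YZ$, and suppose $0<|\tau|\le D^{1/3}$. Then*
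$$Z^{1/2}\sum_{q\le Y}\ \sum_{c:\ g(q,c)\le Y_0}|S_q(c)|\,\nu(c)\ll D^{4+\varepsilon}(D/Y_0)^{-\delta}.$$

We prove this after some preparation. In this section, $f\lesssim g$ means $f\ll D^\varepsilon g$, and all moduli and size parameters are bounded by a fixed power of $D$.

For a cube-full integer $r$, write $r=m^2t$ with $t$ square-free, and put
$$u:=\prod_{p^3\|r}p,\qquad t':=t/u,\qquad v:=\operatorname{rad}(r)/t.$$
Comparing prime exponents shows that $v^2t'$ divides $m/t$.

The next lemma refines averages in [HB83] and [BHB09]. It treats the real place together with $r$, and it retains part of the congruence $F(x)\equiv0$.

**Lemma 5.2.** *Let $r$ be cube-full, let $d$ be coprime to $r$, and let $B\ge1$. Put $V:=(rZB)^{1/3}$, and suppose $|\tau|\ll dV$. For $s\in\{1,v\}$ and any $c_0$,*
$$\sum_{c\equiv c_0\bmod d}|S_r(c)|\,\nu(c)\lesssim V^9r^{1/2}\Big(\frac1s+\frac{t'}{B^{1/2}}\Big(1+\frac sB\Big)^4\Big).$$

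*Proof.* Apply Lemma 2.4, weakening $m\mid F(x)$ to $ts\mid F(x)$. Put $\phi(x):=\mathbf 1_{ts\mid F(x)}N_t(x)^{1/2}$. The sum over $a$ and the factor $t^{1/2}$ account for $r^{1/2}$, so we fix $a$. We also drop the condition on $F(y)$ in $\nu$.

Choose a positive integer $\gamma$ coprime to $m$ such that $V_1:=\gamma\tau/d$ satisfies $V\le|V_1|\lesssim V$. Write $c=c_0+dk/\gamma$ with $k\in\gamma\mathbb Z^9$, and enlarge the range of $k$ to $\mathbb Z^9$. The conditions on $k$ take the form
$$k\equiv\alpha\nabla F(x)+k_0\bmod m,\qquad|k-V_1\nabla F(y)-\zeta|\le|V_1|Z^{-1/2},$$
for a fixed unit $\alpha$ and fixed vectors $k_0,\zeta$.

Majorize the second condition by a nonnegative Schwartz function whose Fourier transform is supported in the unit cube. Majorize $|y|\le1$ by a Gaussian. Poisson summation in $k$ then gives the bound
$$\ll|V_1|^9\sum_{|\xi|\le\Lambda}|G(\xi)I(\xi)|,\qquad\Lambda:=mZ^{1/2}/|V_1|,$$
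where
$$G(\xi):=m^{-9}\sum_{x\bmod m}\phi(x)\,e\Big(\frac{\alpha\,\xi\cdot\nabla F(x)}m\Big),\qquad I(\xi):=\int e^{-\pi\|y\|^2}e\Big(-\frac{V_1\,\xi\cdot\nabla F(y)}m\Big)dy.$$
By (3.1), we have $G(0)I(0)\lesssim1/s$.

Suppose $M_\xi$ has rank $\rho\ge1$. Let $\Delta$ be the absolute value of the product of its nonzero eigenvalues. Since $\xi\cdot\nabla F(y)=\frac12y^tM_\xi y$, evaluating the Gaussian integral gives
$$|I(\xi)|\le(m/|V_1|)^{\rho/2}\Delta^{-1/2}.$$

Factor $G(\xi)$ into its parts modulo $u$ and modulo $m':=m/u$. The first part is $\lesssim1$ by (3.1). In the second part, $\phi$ depends only on $x$ modulo $t's$. Apply Cauchy's inequality over these residue classes, and put $m_1:=m/(ts)$.

The sum of the squared weights is $\lesssim t'^{11}s^8$, by (3.1). In the other factor, expand the square, writing the second variable as $x+t'sz$ with $z$ modulo $m_1$. The sum over $x$ vanishes unless $m_1\mid M_\xi z$, so this factor is at most $m'^9N_{m_1}(\xi)$. Therefore
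$$|G(\xi)|^2\lesssim t'^2s^{-1}m_1^{-9}N_{m_1}(\xi).$$

The product of the nonzero elementary divisors of $M_\xi$ divides every $\rho\times\rho$ minor. It therefore divides $\Delta$, which up to sign is the sum of the principal such minors. Hence $N_{m_1}(\xi)\le m_1^{9-\rho}\Delta$, and
$$|G(\xi)I(\xi)|\lesssim t's^{-1/2}(ts/|V_1|)^{\rho/2}.$$
By Lemma 3.1(1), there are $O(\Lambda^\rho)$ such $\xi$. Since $\Lambda^2ts/|V_1|\le s/B$, summing over $1\le\rho\le9$ gives the result. ∎

**Corollary 5.3.** *The number $\varrho(m)$ of zeros of $F$ modulo $m$ is $O(m^{8+\varepsilon})$.*

*Proof.* Take $Z=B=\tau=d=s=1$ in Lemma 5.2, so that $\nu(0)\gg1$. Since $t'\le r^{1/5}$, we get $S_r(0)\ll r^{37/10+\varepsilon}$ for cube-full $r$. Together with Theorem 1.2(3), this gives $q^{-4}S_q(0)\ll1$ for all $q$. Now use $\varrho(m)=m^8\sum_{q\mid m}q^{-4}S_q(0)$. ∎

We need Ekedahl's sieve [Eke91], in the form given in [BBGW26, §2]. We recall the short proof.

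**Lemma 5.4.** *Let $W\subseteq\mathbb A^9_{\mathbb Z}$ be a fixed closed subscheme with $\dim W_{\mathbb Q}\le n_0\le8$. Let $\mathcal P=\{c_0+dk:k\in\mathbb Z^9,\ |k|\le U\}$, where $U\ge1$ and the elements of $\mathcal P$ have size $D^{O(1)}$. Consider the points $c\in\mathcal P\setminus W(\mathbb Q)$ that reduce into $W$ modulo some square-free $b\ge U$ coprime to $d$. Their number is $\lesssim U^{n_0+1}$.*

*Proof.* Make a linear change of variables and apply Noether normalization. For each $i>n_0$, this gives an integer polynomial $f_i(c_1,\dots,c_{n_0},c_i)$ vanishing on $W$, with constant leading coefficient in $c_i$. Only $O(U^{n_0})$ points of $\mathcal P$ annihilate every $f_i$.

For the other points, fix an $i$ with $f_i\ne0$, and fix the $n_0+1$ coordinates occurring in $f_i$. The divisor bound leaves $\lesssim1$ choices of $b$. Each remaining coordinate then has $\lesssim1$ possible values modulo $b$, and hence $\lesssim1$ possible values in $\mathcal P$. ∎

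Fix $r,d$ and $B_2,B_3,B_4\ge1$. Call $c$ *exceptional* if there are pairwise coprime cube-free integers $b_j\sim B_j$, coprime to $dr$, with the following properties for $j=2,3,4$:

- $c\in W_j(\mathbb F_p)$ for every $p\mid b_j$;
- either $b_j=1$ or $c\notin W_j(\mathbb Q)$.

**Lemma 5.5.** *In the setting of Lemma 5.2, with $B=B_2B_3B_4$,*
$$Z^{1/2}B_2B_3^{3/2}B_4^2\sum_{\substack{c\equiv c_0\bmod d\\ c\text{ exceptional}}}|S_r(c)|\,\nu(c)\lesssim\frac{(rZB)^{4-\delta}}{\operatorname{rad}(r)}.$$

*Proof.* Let $\mathcal S$ denote the sum over $c$. Put
$$\beta:=B_3^{1/2}B_4,\qquad\omega:=\frac{mZ^{1/2}}t,\qquad U:=\frac V{mZ^{1/2}},\qquad\Theta:=\frac{\beta\operatorname{rad}(r)\,\mathcal S}{V^9rZ^{1/2}}.$$
Then $\beta\le B=\omega U^3$ and $1\le\omega\le(rZ)^{1/2}$. We must prove $\Theta\lesssim V^{-1/225}$.

Apply Lemma 2.4, and fix $a$, $x$, and the variable $y$ in $\nu$. Then $c$ lies in a set $\{c_1+dmk:|k|\ll U\}$. Let $\mathcal M$ be the largest number of exceptional points in any set that arises in this way.

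The coefficient of $x_1^3$ in $F$ is nonzero. So the set of $y\in[-1,1]^9$ with $|F(y)|\le Z^{-1/2}$ has volume $O(Z^{-1/6})$. Hence
$$\mathcal S\ll\mathfrak z(r)Z^{-1/6}V^9\,\mathcal MU^{-9},\qquad\mathfrak z(r):=t^{1/2}m^{-8}\sum_{x\bmod m,\ m\mid F(x)}N_t(x)^{1/2}.$$

The function $\mathfrak z$ is multiplicative. Corollary 5.3 gives $\mathfrak z(p^{2k})\ll p^{k\varepsilon}$ and $\mathfrak z(p^{2k+1})\ll p^{5+k\varepsilon}$. Also (3.1) gives $\mathfrak z(p^{2k+1})\ll p^{k+1/2}$.

Consider the local factors of $\mathfrak z(r)\operatorname{rad}(r)\,m/(tr)$. Up to $\varepsilon$-powers, the factor at $p^{2k}$ is $O(p^{1-k})$, where $k\ge2$. The factor at $p^{2k+1}$ is $O(\min(p^{-1/2},p^{4-k}))$. So the product is $\lesssim r^{-1/18}$, and
$$\Theta\lesssim(rZ)^{-1/18}\,\beta\omega^{-1}\,\mathcal MU^{-9}.\tag{5.2}$$

*Case 1: $U>1$.* Put $a_j:=\operatorname{rad}(b_j)\ge B_j^{1/2}$. Then $a_2a_3a_4\ge B^{1/2}\ge U$. We use Theorem 1.2(1) and Lemma 5.4 in three ranges.

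- The points with $a_4\ge U$ number $\lesssim U^5$.
- Suppose $a_4<U\le a_3a_4$. Fix $a_4$ and one of $\lesssim a_4^4$ classes modulo $a_4$, and sieve by $W_3$. The count is $\lesssim\sum_{a_4}a_4^4(U/a_4)^7\ll U^7B_4^{-1}$.
- Suppose $a_3a_4<U$. Fix $a_3,a_4$ and a class modulo $a_3a_4$, and sieve by $W_2$. The count is $\lesssim\sum_{a_3,a_4}a_3^6a_4^4(U/(a_3a_4))^8\ll U^8B_3^{-1/2}B_4^{-3/2}$.

In each range the sieving modulus exceeds $1$, so $c$ is not a rational point of the scheme being used. Altogether,
$$\beta\mathcal MU^{-9}\lesssim BU^{-4}+B^{1/2}U^{-2}+U^{-1}\ll\omega U^{-1/2}.$$
By (5.2), $\Theta\lesssim(rZ)^{-1/18}U^{-1/2}$. This is at most $V^{-1/9}$, because $V\le(rZ)^{1/2}U$.

*Case 2: $U\le1$.* Now $\mathcal M\ll1$, so (5.2) gives
$$\Theta\lesssim(rZ)^{-1/18}U^{-6}.\tag{5.3}$$
We also apply Lemma 5.2. Using $\operatorname{rad}(r)(rZ)^{-1/2}=vt^{-1/2}\omega^{-1}$ and $\omega\ge v^2t'$, we get
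$$\Theta\lesssim U^3v/s+U^{3/2}(1+s/B)^4.$$
If $v\le BU^{-1/4}$, take $s=v$, which gives $\Theta\lesssim U^{1/2}$. Otherwise take $s=1$, and note that $U^3v=Bv/\omega\le B/v<U^{1/4}$.

In both situations $\Theta\lesssim U^{1/4}$. Take the geometric mean of this bound and (5.3), with weights $24/25$ and $1/25$. This gives $\Theta\lesssim(rZ)^{-1/450}\le V^{-1/225}$. ∎

*Proof of Proposition 5.1.* Let $j(c)$ be the largest $j$ with $c\in W_j(\mathbb Q)$, or $0$ if there is none. Write $q=rfb_0b_2b_3b_4$, where $r$ is the cube-full part of $q$. Each remaining factor $p$ or $p^2$ is placed

- in $f$, if $p\mid c$;
- in $b_i$, if $p\nmid c$ and $j_p(c)=i>\max(j(c),1)$;
- in $b_0$, otherwise.

Theorem 1.2(3) gives
$$|S_q(c)|\lesssim f^{5/2}\,b_2b_3^{3/2}b_4^2\,|S_{b_0}(c)S_r(c)|.$$
Fix $j=j(c)$ and dyadic ranges $r\sim R$, $f\sim B_5$, and $b_i\sim B_i$ for $i=2,3,4$. Put $B:=B_2B_3B_4$ and $B_0:=Y/(RBB_5)$, so that $1\le b_0\le B_0$. Also put $\mu:=\min(1,Y_0/B_0)^{1/2}$.

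If $c\notin W_i(\mathbb Q)$, the primes with $j_p(c)\ge i$ divide a nonzero integer of size $D^{O(1)}$ depending only on $c$. So, given $c$, there are $\lesssim1$ choices for $b_2,b_3,b_4$.

Next we sum $|S_{b_0}(c)|$ over $b_0$. If $j\ge1$, the sum is $\lesssim B_0^{1+j/2}$. If $j=0$, write $b_0=g(q,c)\,b_1$. By Theorem 1.2(3) and the preceding paragraph, only $\lesssim1$ values of $b_1$ contribute. The sum is then
$$\lesssim\max_{b_1}\,b_1^{1/2}\min(Y_0,B_0/b_1)\le B_0\mu.$$

Choose a set of $O(\log(2D))$ primes $\ell$ with $B_0^{1/3}\le\ell\lesssim B_0^{1/3}$, large enough that every $q\le Y$ is coprime to one of them. It suffices to treat the terms with $\ell\nmid q$, for one fixed $\ell$.

If $j=0$, there are $\ell^9$ possible classes for $c$ modulo $\ell$. If $j\ge1$, Theorem 1.2(2) leaves $O(\ell^{9-(3j+3)/2})$ classes. The product of the number of classes and the sum over $b_0$ is therefore $\lesssim B_0^4\mu$ for $j=0$, and $\lesssim B_0^{7/2}\le B_0^4\mu$ for $j\ge1$.

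Fix $f$, $r$ and a class modulo $\ell$. Then $c$ lies in a single class modulo $d:=\ell\operatorname{rad}(f)$, and $c$ is exceptional. Moreover,
$$|\tau|\le(B_0B_5RZB)^{1/3}\ll d\,(rZB)^{1/3},$$
so Lemma 5.5 applies. Sum over $f$ and $r$, using the standard bound $\sum_{r\le D}1/\operatorname{rad}(r)\lesssim1$. The total is
$$\lesssim B_0^4\mu\,B_5^{7/2}(RZB)^{4-\delta}\le D^4\mu\,(D/B_0)^{-\delta}\le D^4(D/Y_0)^{-\delta}.\qquad∎$$

## 6. Analysis of the delta method sum

We now evaluate the double sum in (2.1). Throughout, $q\ll Q$.

**Lemma 6.1.** *The series $\mathfrak S$ converges absolutely, and the terms with $c=0$ contribute $\sigma_\infty\mathfrak S+o(1)$.*

*Proof.* We have $g(q,0)=1$. Proposition 5.1 with $Z=\tau=Y_0=1$ therefore gives $\sum_{q\le Y}|S_q(0)|\ll Y^{4-\delta+\varepsilon}$. Also $J_q(0)=\sigma_\infty+O(q/Q)$ by Theorem 2.5. Both claims follow. ∎

Fix $0<\eta<1/100$, and let
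$$\mathcal G:=\{(q,c):g(q,c)>QP^{-\eta}\}.$$

**Lemma 6.2.** *We have*
$$\sum_{(q,c)\notin\mathcal G,\ c\ne0}q^{-4}|S_q(c)J_q(c)|=o(1).$$

*Proof.* Take $\varepsilon$ small in terms of $\eta$. By (2.2) and integration by parts, we may assume $|c|\le P$. We may then ignore errors of size $O(P^{-A})$.

Put $\lambda=q/Q$. Multiply $h(\lambda,\cdot)$ by a fixed smooth cutoff equal to $1$ on $F(\operatorname{supp}w)$, and let $\psi_\lambda$ be the Fourier transform of the product. Then (2.2) gives
$$\psi_\lambda^{(a)}(\theta)\ll_a\lambda^a(1+\lambda|\theta|)^{-A},$$
and we have
$$J_q(c)=\int\psi_\lambda(\theta)\int w(x)\,e\big(\theta F(x)-Pc\cdot x/q\big)\,dx\,d\theta.$$

Restrict to $q\sim Y$. Split the $\theta$-integral smoothly into a central piece $|\theta|\ll Z:=P^{3\varepsilon}$ and dyadic pieces $|\theta|\asymp Z$ with $P^{3\varepsilon}\le Z\ll P^{3\varepsilon}Q/Y$. Larger $\theta$ are negligible.

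On a dyadic piece, integration by parts in $\theta$ shows that the region $|F(x)|\ge Z^{-1/2}$ is negligible. There we may multiply $w(x)$ by a smooth cutoff in $Z^{1/2}F(x)$.

On every piece, localize $x$ by a continuous partition of unity, writing $x=y+Z^{-1/2}z$ with $|z|\le\frac12$. As a function of $z$, the amplitude has bounded derivatives. The phase has gradient $Z^{-1/2}(\theta\nabla F(y)-Pc/q)+O(1)$, and its higher derivatives are bounded. Integration by parts in $z$ bounds the $x$-integral, up to a negligible error, by a constant times
$$\operatorname{vol}\{y\in[-1,1]^9:|\theta\nabla F(y)-Pc/q|\le P^\varepsilon Z^{1/2}\}.\tag{6.1}$$
On a dyadic piece we may add the condition $|F(y)|\ll Z^{-1/2}$.

Put $D_0:=YZ$. Then (6.1) vanishes unless $|c|\ll D_0/P$. Since $c\ne0$, we may assume $P\ll D_0\ll P^{3\varepsilon}Q$.

Put $Z_1:=ZP^{-3\varepsilon}$. We claim that the volume is $O(Z_1^{-9/2}\nu(c))$, where $\nu$ has parameters $(Z_1,\tau)$. On a dyadic piece this holds with $\tau=\theta q/P$, which we use as the variable of integration in place of $\theta$. On the central piece it holds with $\tau=P^\varepsilon D_0/P$, because then $\nu(c)\gg1$ for all relevant $c$. In both cases $|\tau|^3\ll P^{9\varepsilon}D_0$.

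Apply Proposition 5.1 with $YP^{13\varepsilon}$ and $Z_1$ in place of $Y$ and $Z$, and with $Y_0:=D_0P^{-\eta/4}$. The terms with $g(q,c)\le Y_0$ contribute
$$\ll Y^{-4}Z\cdot Z_1^{-5}\,D_0^4\,P^{-\delta\eta/4+O(\varepsilon)}\ll P^{-\delta\eta/4+O(\varepsilon)}.$$

The remaining terms outside $\mathcal G$ satisfy $Y_0<g(q,c)\le QP^{-\eta}$. This forces
$$Z\ll P^{\eta/4},\qquad q/g(q,c)\ll P^{\eta/4},\qquad D_0<QP^{-3\eta/4}.$$
By (5.1), these terms contribute
$$\ll P^{\varepsilon+5\eta/4}\,Y^{-3}Z\,(D_0/P)^9=P^{\varepsilon+5\eta/4}Z^4(D_0/Q)^6\ll P^{\varepsilon-9\eta/4}.$$
There are $O(\log^2P)$ pieces in all, so the lemma follows. ∎

For the pairs in $\mathcal G$, we use cancellation among small divisors of $q$. Let $\mathfrak m(s,s')$ be the mean of $S_s(c)S_{s'}(c)$ over $c$ modulo $ss'$. Appendix A shows that, for $S\ge1$ and $x\ge2$,
$$\sum_{s,s'\sim S}|\mathfrak m(s,s')|\ll S^{3/2},\qquad\sum_{s\le x}\frac{\mathfrak m(s,s)^{1/2}}s\ll\log x.\tag{6.2}$$

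**Lemma 6.3.** *Let $m\ge1$. Let $\mathcal I$ be a set of positive integers $s\le P^{1/5}$ with $QP^{-\eta}<sm\ll Q$. For large $P$, and uniformly in $\eta$,*
$$\sum_{c\in\mathbb Z^9}\Big|\sum_{s\in\mathcal I}(sm)^{-4}S_s(c)J_{sm}(c)\Big|\ll Q^{-1}\Big(\sum_{s,s'\in\mathcal I}|\mathfrak m(s,s')|\Big)^{1/2}.$$

*Proof.* Apply Cauchy's inequality with the polynomial weight $\varpi(c):=(1+\|c\|^2/P)^5$. We have $\sum_c\varpi(c)^{-1}\ll P^{9/2}=Q^3$.

As a function on $\mathbb R^9$, the product $\varpi J_{sm}\overline{J_{s'm}}$ is Schwartz. Its Fourier transform is supported in $|\xi|\le P^{-1/2+\eta}<1/(ss')$. Since $S_sS_{s'}$ has period $ss'$, Poisson summation gives the exact identity
$$\sum_cS_s(c)S_{s'}(c)\,\varpi(c)J_{sm}(c)\overline{J_{s'm}(c)}=\mathfrak m(s,s')\int\varpi J_{sm}\overline{J_{s'm}}.$$

Let $\lambda=q/Q$. By (2.2) and the nonvanishing of $\nabla F$ on $\operatorname{supp}w$, each derivative of order $b$ of $w(x)h(\lambda,F(x))$ has squared $L^2$ norm $O(\lambda^{-1-2b})$. Also $\varpi(c)=(1+\lambda^2\|Pc/q\|^2)^5$. Plancherel's theorem therefore gives
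$$q^{-8}\int\varpi|J_q|^2\ll q^{-8}(q/P)^9\lambda^{-1}=Q^{-5}.$$
So the square of the left side is $\ll Q^3\cdot Q^{-5}\sum_{s,s'}|\mathfrak m(s,s')|$. ∎

*Proof of Theorem 1.3.* Fix $0<\alpha<1/30$, and take $\eta=\alpha/25$. By Lemmas 6.1 and 6.2, it remains to bound the contribution of $\mathcal G$. On $\mathcal G$ we have $QP^{-\eta}<q\ll Q$ and $q/g(q,c)\ll P^\eta$.

List the prime powers exactly dividing $q$, in increasing order of the primes. Let $s(q)$ be the shortest initial product that is at least $P^\alpha$.

*Case 1: $s(q)\le P^{1/5}$.* Write $s=s(q)$ and $q=sm$, so that $S_q=S_sS_m$. By Lemma 6.2, we may replace the condition $(q,c)\in\mathcal G$ by the weaker conditions
$$c\ne0,\qquad QP^{-\eta}<q\ll Q,\qquad m/g(m,c)\ll P^\eta,$$
at a cost of $o(1)$.

For fixed $m$, the range of $s$ is now independent of $c$. Moreover, $S_m(c)\ll P^{5\eta+\varepsilon}$ by (5.1). By Lemma 6.3 and (6.2), the terms with $s\sim S$ contribute
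$$\ll P^{5\eta+\varepsilon}\cdot\frac QS\cdot Q^{-1}S^{3/4}\ll P^{\alpha/5-\alpha/4+\varepsilon}.$$
Summing over dyadic $S$ gives $o(1)$.

*Case 2: $s(q)>P^{1/5}$.* Remove the last prime power $p^k$ from $s(q)$. This leaves a divisor $s<P^\alpha$, and we have $p^k>P^{1/6}$. Since $q/g(q,c)\ll P^\eta$, we must have $k=1$.

Hence every prime factor of $m:=q/s$ exceeds $P^{1/6}$, and so divides $g(q,c)$. There are $O(1)$ such factors, so $S_m(c)\ll1$ by Theorem 1.2(3). By the upper bound sieve, there are $O(Q/(s\log P))$ possible values of $m$ for each $s$. Lemma 6.3 with $\mathcal I=\{s\}$, together with (6.2), bounds the total by
$$\ll\frac1{\log P}\sum_{s<P^\alpha}\frac{\mathfrak m(s,s)^{1/2}}s\ll\alpha$$
for large $P$. The implied constant is independent of $\alpha$.

We conclude that $\limsup_{P\to\infty}|P^{-6}\mathcal N(P)-\sigma_\infty\mathfrak S|\ll\alpha$. Now let $\alpha\to0$. ∎

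*Proof of Theorem 1.1.* Suppose that $F$ is anisotropic but has a nontrivial zero over every $\mathbb Q_p$. By Proposition 3.2(2), we are in the Anisotropic Setup. By §2, $F$ has a nonsingular zero over $\mathbb R$ and over every $\mathbb Q_p$. In particular, a suitable weight $w$ exists.

Absolute convergence gives
$$\mathfrak S=\prod_p\lim_{k\to\infty}p^{-8k}\varrho(p^k).$$
Each factor is positive by Hensel's lemma, so $\mathfrak S>0$. Theorem 1.3 then gives $\mathcal N(P)>0$ for large $P$. Since $0\notin\operatorname{supp}w$, this contradicts anisotropy. ∎

**Remark 6.4.** Here is how the theorem of [BBGW26] follows. Suppose $F$ is anisotropic in ten variables. Then $X$ is geometrically integral, since a linear factor of $F$ and its conjugates would cut out a nonzero rational subspace.

Choose a rational plane meeting $X$ in a geometrically integral curve. This curve has $\mathbb Q_p$-points for all $p$ outside a finite set. For each $p$ in that set, $X$ has a smooth $\mathbb Q_p$-point by [Dem50, Lew52] and §2. Choose a $p$-adic hyperplane containing the plane and meeting $X$ transversally at that point.

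By weak approximation, some rational hyperplane containing the plane is close to all of these. Its intersection with $X$ has points over every $\mathbb Q_p$. Theorem 1.1 then gives a rational point on $X$, a contradiction.

## Appendix A. Second moment calculations

We prove (6.2). Let $R_s$ denote the Ramanujan sum, so that
$$S_s(c)=s^{-5}\sum_{x\bmod s}R_s(F(x))\,e(c\cdot x/s).$$
By orthogonality,
$$\mathfrak m(s,s')=(ss')^{-5}\sum_{x/s+x'/s'\in\mathbb Z^9}R_s(F(x))\,R_{s'}(F(x')).$$
This sum has $\gcd(s,s')^9$ terms, so
$$|\mathfrak m(s,s')|\le(ss')^{-4}\gcd(s,s')^9.\tag{A.1}$$

The function $s\mapsto\mathfrak m(s,s)$ is multiplicative. Since $|R_s(n)|\le\gcd(s,n)$, Corollary 5.3 gives
$$\mathfrak m(s,s)\le s^{-10}\sum_{d\mid s}d^2(s/d)^9\varrho(d)\ll s^\varepsilon.$$
By Cauchy's inequality, $\mathfrak m(s,s')\ll(ss')^\varepsilon$.

There are $O(S^{7/6})$ pairs $s,s'\sim S$ with $\gcd(s,s')>S^{5/6}$. By (A.1), each other pair contributes $O(S^{-1/2})$. This proves the first estimate in (6.2).

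Since $X$ is geometrically integral, the Lang–Weil estimate gives
$$\mathfrak m(p,p)\le p^{-10}\big(p^2\varrho(p)+p^9\big)=1+O(p^{-1/2}).$$
Therefore
$$\sum_{s\le x}\frac{\mathfrak m(s,s)^{1/2}}s\le\prod_{p\le x}\Big(1+\frac1p+O(p^{-3/2})\Big)\ll\log x,$$
which is the second estimate. ∎
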